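# The complexity of uniqueness of unconditional bases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the classification of Banach spaces with a unique unconditional basis (up to permutation), begun by Bourgain, Casazza, Lindenstrauss and Tzafriri, is impossible in a precise sense. The property is complete $\mathbf\Pi^1_2$, even among the coordinate subspaces of a single superreflexive space. For every coanalytic set $C$ we construct a superreflexive space and list all its unconditional bases: they correspond exactly to the finite subsets of $C$. In particular, it is consistent with ZFC that a separable space has uncountably many, but fewer than continuum many, unconditional bases.

## 1. Introduction

Two unconditional bases $u$ and $v$ are *permutatively equivalent*, written $u\sim v$, if some bijection between their index sets makes them equivalent. A Banach space has a *unique unconditional basis* if its normalized unconditional bases form exactly one class under $\sim$.

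Among spaces with a symmetric basis, only $c_0$, $\ell_1$ and $\ell_2$ have this property [20]. Their finite direct sums have it too [10]. Bourgain, Casazza, Lindenstrauss and Tzafriri [5] set out to classify all such spaces, and added $c_0(\ell_1)$, $c_0(\ell_2)$, $\ell_1(c_0)$, $\ell_1(\ell_2)$ and 2-convexified Tsirelson space to the list. Casazza and Kalton added Tsirelson space and some Nakano spaces, and showed that uniqueness passes neither to complemented subspaces [7] nor to $c_0$-products [8]. Recently Albiac and Ansorena [1] proved uniqueness for spaces with few operators, including the convexifications of Gowers' space [12].

Both [7] and [1] express the view that a classification is hopeless. Our purpose is to turn this view into a theorem.

The appropriate language is that of descriptive set theory [4, 17]. A subset of a Polish space is $\mathbf\Sigma^1_2$ if it is a projection of a coanalytic set, and $\mathbf\Pi^1_2$ if its complement is $\mathbf\Sigma^1_2$. A $\mathbf\Pi^1_2$ set is *complete* if every $\mathbf\Pi^1_2$ subset of $\mathbb N^{\mathbb N}$ is a continuous preimage of it. Such a set is not $\mathbf\Sigma^1_2$. The definition of uniqueness, "for every basis there is a permutation", is $\mathbf\Pi^1_2$.

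We prove in Theorem 4.3 that **having a unique unconditional basis is a complete $\mathbf\Pi^1_2$ property**. Thus the spaces in question are not the isomorphs of the members of any analytic or coanalytic list. Nor can they be characterized by Borel conditions on their finite-dimensional structure, by excluding an analytic family of subspaces or complemented subspaces, or by a countable combination of such conditions. For comparison, isomorphism and permutative equivalence are complete analytic equivalence relations [11], and so lie one level lower.

This follows from a description of all the unconditional bases of a large family of spaces (Theorem 3.3). For every coanalytic set $C\subset[3/2,2]$ we obtain **a superreflexive space whose unconditional bases, modulo $\sim$, are in explicit one-to-one correspondence with the finite subsets of $C$** (Theorem 4.2). Consequently ZFC, if consistent, does not prove that the number of unconditional bases of a separable space is either countable or the continuum (Corollary 4.4).

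The idea is to place prescribed bases along the branches of a tree, and to make the norm so rigid across branches that a change of basis can affect only finitely many of them. Trees of bases go back to Schechtman [22], and their use for amalgamating analytic classes to Bossard [4] and Argyros and Dodos [3]. The norm of Section 2 is a superreflexive variant of the constructions in [23, 13, 12, 2], with the coding of Maurey and Rosenthal [21]. The rigidity we seek is modelled on that of Gowers' space [14], whose relevance to uniqueness was noted in [7] and developed in [1]. Section 3 uses the densities $x_nx_n^*$ and a cutting argument suggested by [8, Theorem 4.1]. We prove all the estimates we need.

We now fix some terminology. Scalars are real. A *basis* is a semi-normalized unconditional basis $u$ of a space $[u]$, indexed by a countable (possibly finite or empty) set. We write $u\oplus v$ for the natural basis of $[u]\oplus[v]$, and $u\preceq v$ if $u$ is permutatively equivalent to a subfamily of $v$. The Cantor–Bernstein principle (see [7, Section 2]) says that $u\preceq v\preceq u$ implies $u\sim v$. The word *equivalent* alone involves no permutation.

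A *sequence space* on $I$ is the completion $X$ of $c_{00}(I)$ under a lattice norm with $\|e_t\|=1$ for all $t$. We write $X(F_t)$ for the $X$-sum of spaces $F_t$. The vectors $Ax=\chi_Ax$ are the *restrictions* of $x$. Lattice convexity, concavity, and upper and lower estimates are always meant with constant one. Let $\mathcal U$ be the compact metrizable space of all sequence space norms on $c_{00}(\mathbb N)$, with the topology of pointwise convergence. We identify each such norm with its canonical basis.

We shall use repeatedly the following form of a known principle (compare [7, Theorem 3.4] and [8, Lemma 3.1]).

**Lemma 1.1.** *Let $(x_n)$ be a basis of a complemented subspace of a sequence space $X$, with projection $x\mapsto\sum x_n^*(x)x_n$. Put*
$$\mu_n(A)=\sum_{t\in A}|x_n(t)x_n^*(e_t)|.$$
*Suppose the $A_n$ are finite sets with $\inf_n\mu_n(A_n)>0$, and each $t$ lies in a finite number $d_t$ of them. Then $(x_n)$ is equivalent to a complemented disjoint sequence of finitely supported vectors in $X(\ell_2^{d_t})$. If the $A_n$ are disjoint, then $(x_n)$ is equivalent to $(A_nx_n)$.*

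*Proof.* Model $X(\ell_2^{d_t})$ on $\{(t,m):t\in A_m\}$ and define biorthogonal sequences
$$u_n(t,m)=\delta_{nm}x_n(t),\qquad u_n^*(t,m)=\delta_{nm}\,\mu_n(A_n)^{-1}|x_n^*(e_t)|\operatorname{sgn}x_n(t).$$
In any Banach lattice, Khintchine's inequality gives $\|(\sum|y_n|^2)^{1/2}\|\le\sqrt2\,\mathbb E\|\sum\pm y_n\|$. Applying this in $X$ and $X^*$, we obtain a constant $K$ such that, for finite sums,
$$\Big\|\sum a_nu_n\Big\|\le K\Big\|\sum a_nx_n\Big\|,\qquad \Big\|\sum a_nu_n^*\Big\|\le K\Big\|\sum a_nx_n^*\Big\|.$$
Take $a_n=x^*(x_n)$ in the second inequality, where $x^*\in X^*$. Since $(x_n)$ is complemented, this shows that $Qy=\sum u_n^*(y)x_n$ is bounded. As $Qu_n=x_n$, both assertions follow. ∎

## 2. A sequence space modelled on a tree

In this section we construct the ambient space and prove its rigidity property, Proposition 2.5.

Fix $1<p<2\le q<\infty$ and put $r=2q$. Let $\mathcal K\subset\mathcal U$ be the closed set of $p$-convex and $q$-concave norms, and let $(\kappa_k)$ be dense in $\mathcal K$. Call a finite or infinite sequence $(k_i)$ *coherent* if its consecutive terms satisfy
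$$|\log\kappa_{k_{i+1}}(a)-\log\kappa_{k_i}(a)|\le2^{-i}\qquad(0\ne a\in\mathbb R^i).$$
The map $(k_i)\mapsto\lim\kappa_{k_i}$ is a continuous surjection from the infinite coherent sequences onto $\mathcal K$.

Let $\mathbb T$ be the tree of nonempty finite sequences $((k_i,l_i))_{i\le n}$ with $(k_i)$ coherent and $l_i\in\mathbb N$ arbitrary, ordered by extension. A *branch* $\beta=\{t_1,t_2,\dots\}$ is the set of initial segments of an infinite sequence of this kind. Every node lies on a branch. For $x\in c_{00}(\mathbb T)$ put
$$\kappa_\beta=\lim\kappa_{k_i},\qquad \|x\|_\beta=\kappa_\beta\big((x(t_n))_n\big),\qquad\|x\|_0=\sup_\beta\|x\|_\beta .$$
If $\beta$ and $\gamma$ share $n$ nodes, then $\kappa_\gamma\le e^2\kappa_\beta$ on $\mathbb R^n$. Hence $\|x\|_0\le8\|x\|_\beta$ when $x$ is supported on $\beta$.

Enumerate $\mathbb T$ once and for all. The notation $E<F$ and the term *block sequence* refer to this enumeration. Starting from $n_0=1$ and $m_1=3$, choose successively $s_j\in(q,r]$ and integers $n_j>n_{j-1}$ and $m_{j+1}$ so that
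$$n_{j-1}^{1/q-1/s_j}\le2,\qquad 2n_{j-1}n_j^{1/s_j}\le m_j^{-2}n_j^{1/q},\qquad n_j\ge m_j^{\,j},\qquad m_{j+1}=m_j^2n_j^2. \tag{2.1}$$
Consider the tuples $(j,E_1,\dots,E_d)$, where $j$ is odd, $d\ge0$, and $E_1<\dots<E_d$ are nonempty finite sets. Fix an injection $\sigma$ from these tuples to the even integers, with $\sigma(j,E_1,\dots,E_d)>j$.

For a lattice seminorm $\nu$ on $c_{00}(\mathbb T)$ define
$$\nu^{[n]}(x)=\sup_{\substack{d\le n\\E_1<\dots<E_d}}\Big(\sum_l\nu(E_lx)^q\Big)^{1/q},\qquad \nu^\wedge(x)=\sup_{(E_l)\text{ disjoint}}\Big(\sum_l\nu(E_lx)^r\Big)^{1/r}.$$
Put $\nu_0=\|\cdot\|_0$, and $\nu_j=m_j^{-1}\nu^{[n_j]}$ for even $j\ge2$. For odd $j$ put
$$\nu_j(x)=\frac1{m_j}\sup_{\substack{d\le n_j\\E_1<\dots<E_d}}\Big(\sum_l\nu_{\sigma(j,E_1,\dots,E_{l-1})}(E_lx)^q\Big)^{1/q}.$$
Thus $\nu_j\le m_j^{-1}\nu^{[n_j]}$ for all $j\ge1$.

The map $\Gamma\nu=(\sup_{j\ge0}\nu_j)^\wedge$ is monotone, commutes with increasing limits, and preserves domination by the $\ell_1$-norm. So the iterates $\Gamma^h0$ increase to a norm $\|\cdot\|$ fixed by $\Gamma$. We write $\|\cdot\|_j$ for the associated seminorms and $\mathfrak X$ for the resulting sequence space.

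The norm has a lower $r$-estimate. By Minkowski's inequality, $\Gamma$ preserves upper $p$-estimates. Hence $\mathfrak X$ is superreflexive [19, Theorem 1.f.10].

Let $\mathcal S\subset c_{00}(\mathbb T)$ be closed under restrictions. We say that a function $R:\mathcal S\to[0,\infty)$ has a lower $r$-estimate if $\sum_lR(E_lx)^r\le R(x)^r$ for disjoint sets $E_l$. This property is preserved on forming $(\sum_kR_k^s)^{1/s}$ with $1\le s\le r$. Induction on $h$ gives the following principle.

**(I)** *Suppose $R$ has a lower $r$-estimate on $\mathcal S$. Suppose also that every lattice seminorm $\nu\le\|\cdot\|$ with $\nu\le R$ on $\mathcal S$ satisfies $\nu_j\le R$ on $\mathcal S$ for all $j\ge0$. Then $\|\cdot\|\le R$ on $\mathcal S$.*

For example, $R=8\|\cdot\|_\beta$ has a lower $q$-estimate, so (I) gives
$$\|x\|_\beta\le\|x\|\le8\|x\|_\beta\qquad(\operatorname{supp}x\subset\beta). \tag{2.2}$$

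Call a semi-normalized block sequence $(z_n)$ *transversal* if either $\|z_n\|_0\to0$ or no branch meets the supports of two of its terms. Given such a sequence, let $A_n=\operatorname{supp}z_n$ and $A_0=\mathbb T\setminus\bigcup_{n\ge1}A_n$. Repeat the construction with
$$\|x\|_0'=\max_{n\ge0}\|A_nx\|_0$$
in place of $\|x\|_0$. We obtain a norm $\|\cdot\|'\le\|\cdot\|$, which agrees with $\|\cdot\|$ on vectors supported in a single $A_n$, $n\ge0$.

**Lemma 2.1.** *Every transversal sequence has a subsequence whose associated norm $\|\cdot\|'$ is equivalent to $\|\cdot\|$ on its span.*

*Proof.* For $t\in A_n$, $n\ge1$, let $\omega_t=\sum_{m>n}\sup_{\beta\ni t}\|z_m\|_\beta$. If no branch meets two supports, these numbers vanish. Otherwise pass to a subsequence with $\sum_m|A_1\cup\dots\cup A_{m-1}|\,\|z_m\|_0\le1$. In both cases $\sum_t\omega_t\le1$.

Let $\mathcal S$ consist of the finitely supported $x$ with $|x|\le\sum|z_n|$, and put $\omega(x)=\sum_{t\in\operatorname{supp}x}\omega_t$. By considering the first $A_n$ in which a given branch meets $\operatorname{supp}x$, we see that $\|x\|_0\le\|x\|_0'+\omega(x)$ on $\mathcal S$.

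The function $\omega$ is additive on disjoint vectors. Hence $\nu\le\|\cdot\|'+\omega$ on $\mathcal S$ implies $\nu_j\le\|\cdot\|_j'+\omega$ on $\mathcal S$, first for even and then for odd $j$. By (I), $\|x\|\le\|x\|'+1$ on $\mathcal S$. Finally, $\mathcal S$ contains every $x$ in the span of $(z_n)$ with $\|x\|'\le\inf\|z_n\|$. ∎

*From here through Lemma 2.4 we fix a transversal sequence $(z_n)$, work only with its associated norm, and omit the prime.*

Let $B_1<\dots<B_N$ be finite unions of sets $A_n$, $n\ge1$. For $x$ supported on $\bigcup B_k$, write $x_k=B_kx$. Then $\|x\|_0=\max\|x_k\|_0$, and
$$\|x\|^q\le\sum_k\|x_k\|^q,\qquad\|x\|_j^q\le\sum_k\|x_k\|_j^q. \tag{2.3}$$
Indeed, if $\nu(x)^q\le\sum\|x_k\|^q$ for all such $x$, then $\nu_j(x)^q\le\sum\|x_k\|_j^q$, first for even and then for odd $j$. Now (I) gives the first inequality, and taking $\nu=\|\cdot\|$ gives the second.

For $j\ge1$ and $J\subset\{1,2,\dots\}$ put
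$$\langle\cdot\rangle_j=\big(\|\cdot\|^{[n_{j-1}]}\big)^\wedge,\qquad\|\cdot\|_J=\Big(\sup_{i\in J}\|\cdot\|_i\Big)^\wedge .$$
These seminorms have lower $r$-estimates, and $\|x\|_J$ is subadditive in $J$. Also
$$\|x\|\le\langle x\rangle_j,\qquad\|x\|_{[h,j)}\le m_h^{-1}\langle x\rangle_j,\qquad\|x\|_{[h,\infty)}\le m_h^{-1}\|x\|_{\ell_1}. \tag{2.4}$$
If $J_1,\dots,J_N$ are disjoint, then (2.3) gives
$$\|x\|_i\le\max_k\|x_k\|+\Big(\sum_k\|x_k\|_{[h,\infty)\setminus J_k}^q\Big)^{1/q}\qquad(i\ge h). \tag{2.5}$$

**Lemma 2.2.** *Let $\mathcal S$ be a set of vectors supported on $\bigcup B_k$, closed under restrictions. Let $\rho(x)=(\sum_k\rho_k(x_k)^q)^{1/q}$, where the $\rho_k$ are lattice seminorms with lower $r$-estimates. Suppose $j\ge1$ and*
$$\|x\|_i\le\max_k\|x_k\|+\rho(x)\qquad(x\in\mathcal S,\ i\ge j).$$
*Then $\langle x\rangle_j\le3R(x)$ on $\mathcal S$, where*
$$R(x)=2n_{j-1}\Big(\sum_k\|x_k\|^{s_j}\Big)^{1/s_j}+\rho(x).$$

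*Proof.* Put $n=n_{j-1}$ and $s=s_j$. Note that $R$ has a lower $r$-estimate. Suppose $\nu\le\|\cdot\|$, and $\nu\le R$ on $\mathcal S$. We claim that $\nu^{[n]}\le3R$ on $\mathcal S$.

Take $E_1<\dots<E_d$ with $d\le n$. Write $x=u+v$, where $u$ is the sum of those $x_k$ for which $B_k$ meets more than one $E_l$. Each $E_l$ meets at most two such $B_k$, so
$$\sum_l\nu(E_lu)\le2n\max_k\|x_k\|\le R(x).$$
Each remaining $B_k$ meets at most one $E_l$. By Hölder's inequality and (2.1),
$$\Big(\sum_lR(E_lv)^q\Big)^{1/q}\le2n\cdot n^{1/q-1/s}\Big(\sum_k\|x_k\|^s\Big)^{1/s}+\rho(x)\le2R(x).$$
This proves the claim.

Since $m_i\ge3$, the claim gives $\nu_i\le R$ for $1\le i<j$. The same inequality is clear for $i=0$, and follows from the hypothesis for $i\ge j$. Thus $\|\cdot\|\le R$ on $\mathcal S$ by (I). Now apply the claim to $\nu=\|\cdot\|$ and use the lower $r$-estimate of $R$. ∎

By a *block* we mean a finite linear combination of the $z_n$.

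**Lemma 2.3.** *For each $j\ge1$, every tail of $(z_n)$ has a normalized block $u$ with $\langle u\rangle_j\le12$.*

*Proof.* Let $N=n_j$. We claim that the tail has successive blocks $u_1,\dots,u_N$ of norm at most one whose sum $u$ has norm greater than $N^{1/q}/2$.

If not, then by iteration a sum of $N^h$ distinct vectors $z_n/\|z_n\|$ from the tail has norm at most $2^{-h}N^{h/q}$. Take a large even $i$, and $h$ with $m_i<2^h\le2m_i$. Then $N^h\le m_i^{\,i}\le n_i$, so the same sum has norm at least $N^{h/q}/m_i$. This is a contradiction.

By (2.3), Lemma 2.2 applies with $\rho_k=\|\cdot\|$. It gives $\langle u\rangle_j\le6N^{1/q}\le12\|u\|$. ∎

**Lemma 2.4.** *Let $j\ge1$ and $N=n_j$. Every tail of $(z_n)$ has successive normalized blocks $u_1,\dots,u_N$ such that $w=m_jN^{-1/q}\sum u_k$ satisfies*
$$\|w\|\le42,\qquad\|w\|_{[h,\infty)\setminus\{j\}}\le56/m_h\quad(1\le h\le j).$$

*Proof.* By Lemma 2.3, choose alternately integers $j<i_1<\dots<i_{N+1}$ and blocks $u_k$ so that
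$$\langle u_k\rangle_{i_k}\le12,\qquad \|u_k\|_{\ell_1}/m_{i_{k+1}}\le1/m_{j+1}.$$
Put $J_k=[i_k,i_{k+1})$ and $u=\sum u_k$. By (2.4), $\|u_k\|_{[h,\infty)\setminus J_k}\le13/m_h$ for $h=j,j+1$.

Using (2.5) with $h=j$, Lemma 2.2 gives
$$\langle u\rangle_j\le3(m_j^{-2}+13m_j^{-1})N^{1/q}\le42N^{1/q}/m_j.$$
Next take $h=j+1$ in (2.5) and replace the maximum by $(\sum\|x_k\|^r)^{1/r}$. The right side then has a lower $r$-estimate, so
$$\|u\|_{(j,\infty)}\le N^{1/r}+13N^{1/q}/m_{j+1}\le14N^{1/q}/m_j^2.$$
Thus $\langle w\rangle_j\le42$ and $\|w\|_{(j,\infty)}\le14/m_j$. The result follows from (2.4). ∎

**Proposition 2.5.** *A transversal sequence $(z_n)$ in $\mathfrak X$ is not equivalent to any block sequence $(y_n)$ supported outside $\bigcup_n\operatorname{supp}z_n$.*

*Proof.* Suppose it is. Pass to a subsequence as in Lemma 2.1. Since the $y_n$ are supported in $A_0$, we may use the associated norm for both sequences. We again omit the prime.

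Let $Uz_n=y_n$, with $\|U\|,\|U^{-1}\|\le K$. If $w$ is given by Lemma 2.4 for an even index $i$, then the vectors $Uu_k$ are successive, and so $\|Uw\|_i\ge1/K$.

Fix an odd $j$ and let $N=n_j$. Choose successive blocks $w_1,\dots,w_N$ inductively, with $w_k$ given by Lemma 2.4 for the index
$$j_k=\sigma(j,E_1,\dots,E_{k-1}),\qquad\text{where }E_l=\operatorname{supp}Uw_l.$$
For $w=\sum w_k$ we have
$$\|Uw\|\ge\|Uw\|_j\ge N^{1/q}/(Km_j). \tag{2.6}$$

Put $\tau_k=\|\cdot\|_{(j,\infty)\setminus\{j_k\}}$, so that $\tau_k(w_k)\le56/m_{j+1}$. We claim that every restriction $x$ of $w$ satisfies
$$\|x\|_i\le\max_k\|x_k\|+N^2\Big(\sum_k\tau_k(x_k)^q\Big)^{1/q}\qquad(i\ge j).$$
For $i>j$ this follows from (2.5), as the $j_k$ are distinct.

For $i=j$, take $F_1<\dots<F_d$ with $d\le N$ and put $i_l=\sigma(j,F_1,\dots,F_{l-1})$. It suffices to estimate $\sum_{l,k}\|F_lx_k\|_{i_l}$. If $i_l\ne j_k$, the term is at most $\tau_k(x_k)$. If $i_l=j_k$, then $l=k$ and $F_1=E_1,\dots,F_{l-1}=E_{l-1}$. Such a term vanishes when also $F_l=E_l$, because $E_l\subset A_0$. Hence at most one term with $i_l=j_k$ is nonzero, and it is at most $\max\|x_k\|$. This proves the claim.

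Lemma 2.2 and (2.1) now give
$$\|w\|\le3\big(42m_j^{-2}+56N^2m_{j+1}^{-1}\big)N^{1/q}=294N^{1/q}/m_j^2.$$
Together with (2.6) this yields $m_j\le294K^2$, which is false for large $j$. ∎

## 3. Unconditional bases in the spaces spanned by subtrees

We return to the original norm. For $A\subset\mathbb T$ let $e_A=(e_t)_{t\in A}$ and $X_A=[e_A]\subset\mathfrak X$. A *subtree* is a subset closed under taking nonempty initial segments.

Call $M\subset\mathbb T$ *narrow* if it contains no infinite antichain. A set is narrow if and only if it is a finite union of chains. Indeed, a narrow $M$ has finitely many minimal elements, and each element has finitely many immediate successors in $M$. If $M$ is not a finite union of chains, we can therefore find incomparable $s_1,t_1\in M$ such that the part of $M$ above $t_1$ is not one either. Repeating this above $t_1$ produces an infinite antichain $(s_k)$. The converse is clear.

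Say that a scalar sequence is *peaked* if exactly one of its entries has modulus greater than $1/2$.

**Lemma 3.1.** *Let $g_k\in\ell_1$ be non-peaked sequences with $\sum_ig_k(i)=1$ and $g_k\to0$ pointwise. Suppose $\inf_k\|D_kg_k\|_{\ell_1}>0$ for some sets $D_k$. Then, along a subsequence, there are disjoint finite sets $A_k\subset D_k$ and $A_k'$ such that the sets $A_k\cup A_k'$ are successive and $\|A_kg_k\|_{\ell_1}$, $\|A_k'g_k\|_{\ell_1}$ are bounded away from zero.*

*Proof.* Take $0<\eta\le1/4$ below the given infimum. Let $A_k$ be a minimal finite subset of $D_k$ of $|g_k|$-mass greater than $\eta$. Either $A_k$ is a singleton or its mass is at most $2\eta$. In both cases its complement has mass at least $1/2$; for a singleton this holds because $g_k$ is not peaked. Choose a finite $A_k'$ in the complement with mass greater than $\eta$. Since $g_k\to0$ pointwise, we can pass to a subsequence and discard initial parts of mass less than $\eta/2$ to make the sets successive. ∎

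**Theorem 3.2.** *Let $T$ be an infinite subtree and $(x_n)$ an unconditional basis of $X_T$. Then there are narrow sets $M,B\subset T$ such that*
$$(x_n)\sim e_{T\setminus M}\oplus w,$$
*where $w$ is a complemented disjoint sequence of finitely supported vectors in a space $X_B(\ell_2^{d_t})$ with all $d_t$ finite.*

*Proof.* Assume $\|x_n\|=1$ and consider the matrix $f_n(t)=x_n(t)x_n^*(e_t)$, with rows $n\in\mathbb N$ and columns $t\in T$. Each row and each column is absolutely summable, with sum one. Let $\mu_n(A)=\sum_{t\in A\cap T}|f_n(t)|$. Call $n$ and $t$ *partners* if $|f_n(t)|>1/2$, and call a row or column *bad* if it is not peaked.

*Step 1. There is no infinite sequence of distinct bad rows $n(k)$ and sets $D_k$ such that $\inf\mu_{n(k)}(D_k)>0$ and either $\|D_kx_{n(k)}\|_0\to0$ or no branch meets two of the $D_k$.*

Otherwise take $A_k,A_k'$ from Lemma 3.1. By Lemma 1.1, both $(A_kx_{n(k)})$ and $(A_k'x_{n(k)})$ are equivalent to $(x_{n(k)})$. The first is transversal, contrary to Proposition 2.5.

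*Step 2. There is $0<\delta<1/2$ such that each bad row $n$ has a branch $\beta_n$ with $\mu_n(\beta_n)>2\delta$.*

Otherwise there are distinct bad rows $n(k)$ with $\sup_\beta\mu_{n(k)}(\beta)\le\frac12k^{-r}$. Delete branches from the support of $x_{n(k)}$ one at a time, each time choosing a $\beta$ on which the remaining vector has $\|\cdot\|_\beta>1/k$. By the lower $r$-estimate, this stops after at most $k^r$ steps. The remaining set $D_k$ satisfies $\|D_kx_{n(k)}\|_0\le1/k$ and $\mu_{n(k)}(D_k)\ge1/2$, contrary to Step 1.

For a bad row $n$, let $t_n$ be the first node of $\beta_n$ at which the accumulated $\mu_n$-mass exceeds $\delta$. Then $t_n\in T$. The initial segments of $t_n$ have total mass greater than $\delta$, and so do its extensions, $t_n$ being included in both. Let $M_0$ consist of these nodes $t_n$ and all partners of bad rows.

*Step 3. The set $M_0$ is narrow.*

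Each bad row contributes finitely many nodes. An infinite antichain in $M_0$ would therefore give distinct bad rows having mass greater than $\delta$ on the cones above pairwise incomparable nodes. No branch meets two such cones, so this contradicts Step 1.

*Step 4. The set $M_1$ of bad columns is narrow.*

Suppose $(t(k))$ is an infinite antichain of bad columns, listed in the order of the enumeration. Apply Lemma 3.1 to these columns, with $D_k=\mathbb N$, and put
$$y_k=\sum_{n\in A_k}x_n^*(e_{t(k)})x_n,\qquad y_k'=\sum_{n\in A_k'}x_n^*(e_{t(k)})x_n.$$
Apply Lemma 1.1 with $X_T$ regarded as a sequence space with canonical basis $(x_n)$. It shows that both $(y_k)$ and $(y_k')$ are equivalent to $(e_{t(k)})$.

Choose $a_k,a_k'$ with $\max(|a_k|,|a_k'|)=1$ so that $v_k=a_ky_k+a_k'y_k'$ vanishes at $t(k)$. All the vectors $y_k,y_k'$ are disjoint with respect to $(x_n)$, so $(v_k)$ is also equivalent to $(e_{t(k)})$. It is weakly null, by reflexivity.

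Along a subsequence we can thus find successive finite sets $E_k\ni t(k)$ such that $(E_kv_k)$ is equivalent to $(v_k)$. The supports of the $E_kv_k$ avoid every $t(l)$ in this subsequence. Since $(e_{t(k)})$ is transversal, this contradicts Proposition 2.5.

To finish, let $M=M_0\cup M_1$, and let $B$ be the set of all initial segments of members of $M$. Both are narrow. Each $t\in T\setminus M$ has exactly one partner $\pi(t)$. This row is not bad, so $\pi$ is injective. Lemma 1.1, applied with the singletons $\{t\}$, shows that $(x_{\pi(t)})_{t\in T\setminus M}$ is equivalent to $e_{T\setminus M}$.

A row $n$ outside the range of $\pi$ is either bad or has its partner in $M$. In both cases $\mu_n(B)>\delta$. Since $f_n\to0$ pointwise, we can choose for these rows finite sets $A_n\subset B$ with $\mu_n(A_n)>\delta/2$, so that each node lies in only finitely many of them. Lemma 1.1 supplies $w$. ∎

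A class of bases is an *ideal* if it contains the finite bases, is closed under $\oplus$, and contains $u$ whenever it contains some $v\succeq u$. We consider only ideals whose infinite members are permutatively equivalent to members of $\mathcal K$. A pair of ideals $\mathcal F\subset\mathcal G$ is *admissible* if the following conditions hold.

**(a)** If the canonical basis of a sequence space $Y$ is in $\mathcal G$ and the $d_t$ are finite, then every semi-normalized complemented disjoint sequence of finitely supported vectors in $Y(\ell_2^{d_t})$ is in $\mathcal G$.

**(b)** For each $v\in\mathcal F$ there is $v'\in\mathcal F$ with $v\oplus v'\sim v'$.

**(c)** For each $w\in\mathcal G$ there is $v\in\mathcal F$ such that $[w]\oplus[v]$ is isomorphic to $[v]$.

A subtree $T$ *represents* $\mathcal F$ if $\kappa_\beta\in\mathcal F$ for every branch $\beta\subset T$, and every infinite $v\in\mathcal F$ satisfies $v\sim\kappa_\beta$ for infinitely many branches $\beta\subset T$.

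**Theorem 3.3.** *Let $\mathcal F\subset\mathcal G$ be admissible and let $T$ represent $\mathcal F$. Up to permutative equivalence, the unconditional bases of $X_T$ are exactly the bases $e_T\oplus w$ with $w\in\mathcal G$. Moreover, for $w,w'\in\mathcal G$,*
$$e_T\oplus w\preceq e_T\oplus w'\iff w\preceq w'\oplus v\ \text{ for some }v\in\mathcal F.$$

*Proof.* If $A\subset T$ is narrow, then $e_A\in\mathcal F$ by (2.2).

Conversely, if $e_A\in\mathcal G$ then $A$ is narrow. For suppose $A$ contains an infinite antichain. The corresponding unit vectors form a transversal sequence, on whose span $\|\cdot\|'=\|\cdot\|$. By (2.3) and the $q$-concavity of the members of $\mathcal K$, this sequence is equivalent to the basis of $\ell_q$. Its even and odd terms are then equivalent, contrary to Proposition 2.5.

Next we show that
$$e_{T\setminus M}\oplus v\sim e_{T\setminus M}\qquad(M\subset T\text{ narrow},\ v\in\mathcal F). \tag{3.1}$$
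Apply (b) to $v$ with one vector adjoined. By the Cantor–Bernstein principle, the resulting $v'\in\mathcal F$ absorbs both $v$ and any finite basis. In particular, $v'$ is infinite and is permutatively equivalent to each of its cofinite subfamilies. Only finitely many branches meet $M$ in an infinite set. Hence some branch $\beta\subset T$ satisfies $e_{\beta\setminus M}\sim v'$, and (3.1) follows. Taking $v=e_M$ gives $e_{T\setminus M}\sim e_T$.

Theorem 3.2 and (a) now show that every unconditional basis of $X_T$ has the stated form. Conversely, given $w\in\mathcal G$, take $v$ as in (c). By (3.1),
$$X_T\oplus[w]\cong X_T\oplus[v]\oplus[w]\cong X_T\oplus[v]\cong X_T.$$

Finally, if $e_T\oplus w\preceq e_T\oplus w'$, then $w\sim e_A\oplus w''$ with $A\subset T$ and $w''\preceq w'$. Here $e_A\in\mathcal G$, so $A$ is narrow and $e_A\in\mathcal F$. The reverse implication follows from (3.1). ∎

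Every analytic ideal is represented by a subtree. We shall need this fact with a parameter.

**Lemma 3.4.** *Let $(\mathcal F_\alpha)_{\alpha\in\mathbb N^{\mathbb N}}$ be ideals such that $\{(\alpha,\kappa)\in\mathbb N^{\mathbb N}\times\mathcal K:\kappa\in\mathcal F_\alpha\}$ is analytic. Then there are subtrees $T_\alpha$ representing $\mathcal F_\alpha$ such that $\alpha\mapsto T_\alpha\in2^{\mathbb T}$ is continuous.*

*Proof.* The set of pairs $(\alpha,k)$ with $k=(k_i)$ coherent and $\lim\kappa_{k_i}\in\mathcal F_\alpha$ is analytic. It is therefore the projection of a closed set $Z$ of triples $(\alpha,k,l)\in(\mathbb N^{\mathbb N})^3$. By inserting a dummy coordinate, we may assume that membership of $Z$ does not depend on $l_1$.

Put $((k_i,l_i))_{i\le n}$ in $T_\alpha$ if $((\alpha_i,k_i,l_i))_{i\le n}$ is an initial part of a member of $Z$. This condition involves only $\alpha_1,\dots,\alpha_n$, which gives continuity. As $Z$ is closed, the branches of $T_\alpha$ correspond exactly to the pairs $(k,l)$ with $(\alpha,k,l)\in Z$. Varying $l_1$ gives infinitely many branches for each member of $\mathcal F_\alpha\cap\mathcal K$. ∎

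## 4. Uniqueness and the number of unconditional bases

From now on $p=4/3$, $q=2$ and $P=[3/2,2]$. Let $\mathcal L$ be the class of finite-dimensional sequence spaces which are $4/3$-convex and 2-concave. It contains $\ell_\theta^n$ for $4/3\le\theta\le2$. It is closed under taking spans of normalized disjoint sequences and under substitution $F(F_1,\dots,F_d)$.

For $\theta\in P$, let $\mathcal G_\theta$ be the ideal of bases permutatively equivalent to the canonical basis of a finite or infinite product $\ell_\theta(F_n)$ with $F_n\in\mathcal L$. By compactness in each dimension, there is a sequence $(G_n)$ in $\mathcal L$ such that the basis of each member of $\mathcal L$ is 2-equivalent to that of infinitely many $G_n$. Let $b_\theta$ be the canonical basis of $\ell_\theta(G_n)$. Then $w\preceq b_\theta$ for all $w\in\mathcal G_\theta$.

Say that $F\in\mathcal L$ *$K$-embeds* in a basis $w$ if its canonical basis is $K$-equivalent to a subfamily of $w$. Call $w$ *full* if, for some $K$, every $F\in\mathcal L$ $K$-embeds in $w$. By embedding $\ell_2^m(F)$ for large $m$, we see that a full basis remains full, with the same $K$, after finitely many vectors are deleted.

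**Lemma 4.1.** *Let $\theta\in P$.*

1. *If $w\oplus w'$ is full, then $w$ or $w'$ is full.*
2. *If $w\in\mathcal G_\theta$ is full, then $w\sim b_\theta$.*
3. *If $v\in\mathcal G_\theta$ is not full, there is a non-full $v'\in\mathcal G_\theta$ with $v\oplus v'\sim v'$.*
4. *There is a non-full $a_\theta\in\mathcal G_\theta$ such that $[w]\oplus[a_\theta]\cong[a_\theta]$ for all $w\in\mathcal G_\theta$.*

*Proof.* (1) Split the basis of $F(G)$ into two parts. Either the second part contains a whole copy of $G$, or the first meets every copy of $G$ and so contains a copy of $F$. Hence if $F$ does not $K$-embed in $w$ and $G$ does not $K$-embed in $w'$, then $F(G)$ does not $K$-embed in $w\oplus w'$.

(2) We can choose $K$-embeddings of $G_1,G_2,\dots$ in disjoint groups of summands of $w$. Thus $b_\theta\preceq w\preceq b_\theta$.

(3) Take $v$ to be the canonical basis of a product as above, and let $v'$ be the natural basis of $\ell_\theta([v])$. Then $v'\in\mathcal G_\theta$ and $v\oplus v'\sim v'$. Suppose $v'$ is full with constant $K$, and choose $F$ which does not $K$-embed in $v$.

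Put $F^{(1)}=F$ and $F^{(k+1)}=F(F^{(k)})$. By the argument of (1), whenever the basis of $F^{(k)}$ is split into $k$ parts, one part contains a copy of $F$. Now $K$-embed $\ell_{4/3}^k(F^{(k)})$ in $v'$. Each of the $k$ copies of $F^{(k)}$ must meet more than $k$ copies of $v$. We can therefore select one vector from each, lying in distinct copies of $v$. Their sum gives $k^{3/4}\le Kk^{1/\theta}\le Kk^{2/3}$, which is false for large $k$.

(4) We use averaging projections, as in [18]. Let $d=\dim G_n$, and let $H_n\in\mathcal L$ be the space of $x=(x_1,\dots,x_d)$, $x_i\in\mathbb R^n$, with
$$\|x\|_{H_n}^2=\frac{\|x\|_{\ell_2}^2+n^{-1/2}\|x\|^2_{G_n(\ell_{4/3}^n)}}{1+n^{-1/2}}.$$
Define $J:G_n\to H_n$ and $Q:H_n\to G_n$ by
$$(J\xi)_i=n^{-1/2}\xi_i(1,\dots,1),\qquad(Qx)_i=n^{-1/2}\sum_{l=1}^nx_i(l).$$
Then $QJ$ is the identity. By 2-concavity $\|J\|\le\sqrt2$, and by Hölder's inequality $\|Q\|\le\sqrt2$.

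Let $a_\theta$ be the canonical basis of $\ell_\theta(H_n)$. Then $[b_\theta]$ is isomorphic to a complemented subspace of $[a_\theta]$. Since $w\oplus b_\theta\sim b_\theta$ by (2), we get $[w]\oplus[a_\theta]\cong[a_\theta]$.

If $x\in H_n$ has at most $n$ nonzero coordinates, then
$$\|x\|_{G_n(\ell_{4/3}^n)}\le\|x\|_{\ell_{4/3}}\le n^{1/4}\|x\|_{\ell_2},$$
and so $\|x\|_{H_n}\le\sqrt2\|x\|_{\ell_2}$. Hence the sum of any $k$ vectors of $a_\theta$ outside the first $k$ summands has norm at most $\sqrt2k^{2/3}$. A full basis would contain uniformly equivalent copies of $\ell_{4/3}^k$ there. So $a_\theta$ is not full. ∎

For a finite set $S\subset P$ write $b_S=\bigoplus_{\theta\in S}b_\theta$.

**Theorem 4.2.** *Let $C\subset P$ be coanalytic. There is a subtree $T$ such that the unconditional bases of the superreflexive space $X_T$ are, up to permutative equivalence, exactly*
$$e_T\oplus b_S,\qquad S\subset C\text{ finite}.$$
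*Moreover, $e_T\oplus b_S\preceq e_T\oplus b_{S'}$ if and only if $S\subset S'$. In particular, distinct sets $S$ give permutatively inequivalent bases.*

*Proof.* Let $\mathcal G$ be the ideal of bases permutatively equivalent to sums $v_1\oplus\dots\oplus v_m$, with $v_i\in\mathcal G_{\theta_i}$ and $\theta_i\in P$. Using the $\ell_2$-norm for the finite sum, we see that its infinite members are permutatively equivalent to members of $\mathcal K$. Let $\mathcal F(C)$ be the ideal of those bases having such a representation in which
$$\text{for each }i,\text{ either }\theta_i\notin C\text{ or }v_i\text{ is not full}. \tag{4.1}$$

We first check that $\mathcal F(C)\subset\mathcal G$ is admissible. Conditions (b) and (c) follow from Lemma 4.1(3) and (4).

For (a), note that $Y(\ell_2^{d_t})$ is again, up to an equivalent lattice norm, a direct sum of $m$ spaces of the form $\ell_\theta(F_n)$ with $F_n\in\mathcal L$. In the notation of Lemma 1.1, each vector of a complemented disjoint sequence has mass at least $1/m$ on one of these spaces. By that lemma we may assume that each vector lies in one of them. It therefore suffices to show that a normalized disjoint sequence of finitely supported vectors in $\ell_\theta(F_n)$ belongs to $\mathcal G_\theta$.

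This is a simple case of the blocking argument of [16]. Each $F_n$ meets finitely many of the supports, and each support meets finitely many $F_n$. So there are consecutive finite intervals $J_1,J_2,\dots$ covering $\mathbb N$ such that each vector is supported on the summands indexed by some $J_l\cup J_{l+1}$. Group the vectors according to $l$. The groups with $l$ even span an $\ell_\theta$-product of members of $\mathcal L$, and so do those with $l$ odd. This proves (a).

Next, $\mathcal F(C)\cap\mathcal K$ is analytic. Indeed, $\kappa$ belongs to it exactly when there exist

- integers $m,K$ and exponents $\theta_1,\dots,\theta_m\in P$,
- a partition of $\mathbb N$ into finite, possibly empty, sets $I_{i,n}$ ($i\le m$, $n\in\mathbb N$), and
- norms from $\mathcal L$ on these sets,

such that $\kappa$ is $K$-equivalent to the resulting sum and (4.1) holds. The equivalence is a Borel condition. So is fullness, which need only be tested on the $G_n$. The condition $\theta_i\notin C$ is analytic.

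By Lemma 3.4 some $T$ represents $\mathcal F(C)$, and Theorem 3.3 applies. By Lemma 4.1(2), every $w\in\mathcal G$ satisfies $w\sim b_S\oplus v$ with $S\subset C$ finite and $v\in\mathcal F(C)$. Then $e_T\oplus w\sim e_T\oplus b_S$ by (3.1). So the list is correct.

Suppose finally that $e_T\oplus b_S\preceq e_T\oplus b_{S'}$ and $\theta\in S$. By Theorem 3.3,
$$b_\theta\preceq b_{S'}\oplus v_1\oplus\dots\oplus v_m,$$
where the $v_i$ satisfy (4.1). By Lemma 4.1(1), some full subfamily of $b_\theta$ is permutatively equivalent to a subfamily of a single summand $b_{\theta'}$ or $v_i$. That summand is then full.

Every infinite member of $\mathcal G_\theta$ has a subsequence equivalent to the basis of $\ell_\theta$. Hence the ideals for different exponents have no infinite member in common, and the exponent of the summand is $\theta$. Since $\theta\in C$, (4.1) excludes the $v_i$. Thus $\theta\in S'$. The converse implication is obvious. ∎

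**Theorem 4.3.** *The set of $\kappa\in\mathcal U$ such that $[\kappa]$ has a unique unconditional basis is complete $\mathbf\Pi^1_2$. So is the set of infinite $A\subset\mathbb T$ such that the subspace $X_A$ of the superreflexive space $\mathfrak X$ has a unique unconditional basis.*

*Proof.* Isomorphism of the spans and permutative equivalence are analytic relations on $\mathcal U$. Uniqueness for $[\kappa]$ is the statement
$$\forall\kappa'\in\mathcal U\quad\big([\kappa']\not\cong[\kappa]\ \text{ or }\ \kappa'\sim\kappa\big),$$
and is therefore $\mathbf\Pi^1_2$. Listing an infinite set $A$ in the order of the enumeration gives a continuous map $A\mapsto e_A\in\mathcal U$. So both sets are $\mathbf\Pi^1_2$, and it suffices to prove that the second is complete.

Let $D\subset\mathbb N^{\mathbb N}$ be $\mathbf\Pi^1_2$. Identifying $\mathbb N^{\mathbb N}$ with the irrationals in $P$, we find a coanalytic set $C\subset\mathbb N^{\mathbb N}\times P$ whose section $C_\alpha$ is empty exactly when $\alpha\in D$.

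The description of $\mathcal F(C)$ in the preceding proof shows that $\{(\alpha,\kappa):\kappa\in\mathcal F(C_\alpha)\cap\mathcal K\}$ is analytic. Lemma 3.4 gives a continuous map $\alpha\mapsto T_\alpha$ with $T_\alpha$ representing $\mathcal F(C_\alpha)$. Each $T_\alpha$ is infinite, since $\mathcal F(C_\alpha)$ contains the basis of $\ell_2$. The proof of Theorem 4.2 applies to any representing subtree. Hence
$$X_{T_\alpha}\text{ has a unique unconditional basis}\iff C_\alpha=\emptyset\iff\alpha\in D.\qquad∎$$

*Remark.* A norm on $c_{00}$ can be converted in a Borel way into a subspace of $C[0,1]$ isometric to its completion (see [9]). Also, having an unconditional basis is an analytic property. So the spaces with a unique unconditional basis form a complete $\mathbf\Pi^1_2$ set, with respect to Borel reductions, in the standard Borel space of separable Banach spaces of [4].

We turn finally to the number of unconditional bases of a space, counted modulo $\sim$. By Burgess' theorem [6], an analytic equivalence relation has either at most $\aleph_1$ or exactly $2^{\aleph_0}$ classes. So $\aleph_1$ is the only value strictly between $\aleph_0$ and $2^{\aleph_0}$ that this number could take. We write $L$ for Gödel's constructible universe.

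**Corollary 4.4.** *For every infinite $\mathbf\Sigma^1_2$ set $D$ of reals, there is a superreflexive space with exactly $|D|$ unconditional bases. In particular, there is one with exactly $|\omega_1^L|$ unconditional bases. Hence, if ZFC is consistent, it is consistent that $\aleph_1<2^{\aleph_0}$ and that some superreflexive space has exactly $\aleph_1$ unconditional bases.*

*Proof.* By the Novikov–Kondô uniformization theorem [17, 36.14], $D$ is a one-to-one projection of a coanalytic set. By a Borel isomorphism we obtain a coanalytic $C\subset P$ with $|C|=|D|$. Apply Theorem 4.2.

The constructible reals form a $\mathbf\Sigma^1_2$ set of cardinality $|\omega_1^L|$. After $\aleph_2$ Cohen reals are added to $L$, we have $\omega_1^L=\omega_1$ and $2^{\aleph_0}=\aleph_2$. For both facts see [15]. ∎

We do not know whether ZFC alone proves the existence of a space with exactly $\aleph_1$ unconditional bases.
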